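\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}

\title{Weightless coisotropic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Usher conjectured that, in a geometrically bounded symplectic manifold, the Hofer norm induces a nondegenerate metric on the Hamiltonian orbit of every compact coisotropic submanifold. This is known for hypersurfaces and for Lagrangian submanifolds. We show that it fails in every intermediate codimension and in every symplectic manifold: any coisotropic submanifold of such a codimension can be modified in an arbitrarily small ball so that the induced pseudometric is degenerate. In the intermediate codimensions greater than two we construct, again in every symplectic manifold, compact coisotropic submanifolds whose pseudometric vanishes identically and whose displacement energy is zero. Such submanifolds also exist in codimension two in suitable products. This disproves the coisotropic intersection property conjectured by Ginzburg.
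\end{abstract}

\maketitle

\section{Introduction}

The group $Ham(M,\omega)$ of compactly supported Hamiltonian diffeomorphisms of a symplectic manifold carries the Hofer norm $\|\cdot\|$. On the orbit of a closed subset $N\subset M$ this norm induces the \textbf{Chekanov--Hofer pseudometric}
\[ \delta(N_0,N_1)=\inf\{\|\phi\| \mid \phi\in Ham(M,\omega),\ \phi(N_0)=N_1\}. \]
Following Usher \cite{U14}, we call $N$ \textbf{CH-rigid} if $\delta$ is nondegenerate and \textbf{weightless} if $\delta$ is identically zero. A related invariant is the displacement energy $e(N,M)$, the infimum of $\|\phi\|$ over those $\phi$ with $\phi(N)\cap N=\varnothing$. It vanishes whenever $N$ is weightless and displaceable.

Chekanov \cite{Ch00} proved that compact Lagrangian submanifolds of geometrically bounded symplectic manifolds are CH-rigid. The main theorem of \cite{U14} says that connected hypersurfaces are CH-rigid as well, whereas generic submanifolds of codimension at least two are weightless. Usher also showed that a CH-rigid submanifold must be coisotropic, and he proposed the converse.

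\begin{conj}[{\cite[Conjecture 1.2]{U14}}]\label{conj}
Every compact coisotropic submanifold of a geometrically bounded symplectic manifold is CH-rigid.
\end{conj}

Earlier, Ginzburg \cite[Section 1.1]{Gi} had conjectured that compact coisotropic submanifolds have positive displacement energy. Both statements are known under additional hypotheses on the characteristic foliation. Positivity of the displacement energy was proved for stable coisotropic submanifolds, under various assumptions on $M$ or $N$, in \cite{Gi,Ke,U11}, and for regular ones in \cite{SZ}. CH-rigidity was proved in \cite{U14} for regular ones and for certain stable ones. With no hypothesis on the foliation, every coisotropic submanifold is \emph{locally} rigid \cite{U22}, a fact closely tied to the $C^0$-rigidity theorem of \cite{HLS}.

We show that both conjectures are false.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a symplectic manifold of dimension $2n$, and let $2\leq k\leq n-1$.
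\begin{itemize}
\item[(i)] Let $N_0\subset M$ be a coisotropic submanifold of codimension $k$ which is closed as a subset, and let $O$ be an open set that meets $N_0$. Then there is a coisotropic submanifold $N$ of codimension $k$ which agrees with $N_0$ outside a compact subset of $O$ and is not CH-rigid. If $N_0$ is connected then so is $N$.
\item[(ii)] If $k\geq 3$, then $M$ contains a compact connected coisotropic submanifold $N$ of codimension $k$ which is weightless and has $e(N,M)=0$.
\item[(iii)] The conclusion of (ii) also holds for $k=2$ when $M=Z\times\R^4$, with $Z$ any compact symplectic manifold of dimension $2n-4$.
\end{itemize}
\end{theorem}

\begin{proof} Part (i) is proved in Section \ref{local}, and parts (ii) and (iii) in Section \ref{weightless}.\end{proof}

This determines exactly the codimensions in which Conjecture \ref{conj} holds.

\begin{cor}\label{sharp}
Let $(M,\omega)$ be a geometrically bounded symplectic manifold of dimension $2n$ and let $1\leq k\leq n$. Then all compact connected coisotropic submanifolds of $M$ of codimension $k$ are CH-rigid if and only if $k=1$ or $k=n$.
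\end{cor}

\begin{proof} The case $k=1$ is \cite[Theorem 1.1(i)]{U14} and the case $k=n$ is \cite{Ch00}. For the other values of $k$, apply Theorem \ref{main}(i) to a small copy of $S^{2(n-k)+1}\times (S^1)^{k-1}$ in a Darboux ball.
\end{proof}

In particular Conjecture \ref{conj} fails in $\R^6$. Ginzburg's conjecture fails in $\R^8$, and also in $T^2\times\R^4$.

Two earlier flexibility results are closest to ours. Sikorav's example \cite[Section 4]{Ch00} is a weightless compact Lagrangian submanifold, but its ambient manifold is not geometrically bounded. Ginzburg and G\"urel \cite{GG} found hypersurfaces whose \emph{leafwise} intersections can be removed with arbitrarily little energy, but hypersurfaces are CH-rigid.

\begin{remark}
Cant and Zhang \cite{CZ} ask whether every compact coisotropic submanifold $N$ has positive Lagrangian capacity. This would mean that all neighborhoods of $N$ contain compact Lagrangian submanifolds whose minimal holomorphic disc area is bounded below uniformly. That area is at most the displacement energy \cite{Ch98}, so Theorem \ref{main}(ii) gives a negative answer in $\R^{2n}$ for $n\geq 4$. Their question about hypersurfaces is not affected.
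\end{remark}

\begin{remark}\label{open}
One case is left open: we do not know whether a compact coisotropic submanifold of codimension two in $\R^{2n}$, $n\geq 3$, can be weightless or have zero displacement energy. The examples in Theorem \ref{main}(i) contain compact Lagrangian submanifolds, so in a geometrically bounded manifold they are neither CH-rigid nor weightless (Remark \ref{spheres}).
\end{remark}

\subsection{Outline of the paper}
The proofs use no holomorphic curves. We begin with a product $Z\times L\subset Z\times X$, where $L$ is a Lagrangian surface in a symplectic $4$-manifold $X$, and we alter it in two ways, both described in Section \ref{operations}. The first gives the characteristic foliation prescribed holonomy. The second creates a vanishing cycle: a loop in $L$ that bounds a disc in the leaf over $z$ when $z$ lies outside a region $D\subset Z$, but no longer does so in the middle of $D$. There we can arrange that the loop has positive action.

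Section \ref{energy} contains the basic estimate. Roughly, a thickened circle in $L$, multiplied by a set $U\subset Z$, can be removed from $N$ by expanding it across such vanishing cycles. This works provided that every point of $U$ picks up positive action from at least one of them. The cost is comparable to the energy needed to move $U$ away from each of the corresponding regions $D$, \emph{one region at a time}.

In Section \ref{construction} we transport two fixed vanishing cycles by long holonomy paths. Their regions $D$ then become two interlaced families of thin fingers which together cover $U$, while each family can be avoided with energy as small as we like. Sections \ref{weightless} and \ref{local} place the construction inside the manifolds of Theorem \ref{main}.

\subsection{Notation and conventions}
\begin{itemize}
\item Hamiltonian vector fields are defined by $\omega(\cdot,X_F)=dF$, and $\phi_F^t$ denotes the flow. Cotangent bundles carry the form $\sum dp\wedge dq$, so $\dot q=\partial_pF$ and $\dot p=-\partial_qF$.
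\item The Hofer norm $\|\phi\|$ is the infimum of $\int_0^1(\max F_t-\min F_t)\,dt$ over compactly supported Hamiltonians generating $\phi$.
\item For a symplectic manifold $(Z,\omega_Z)$ and $\ep>0$ we write $Z_\ep=(Z,\ep\omega_Z)$. The flow of $\ep K$ on $Z_\ep$ is the flow of $K$ on $Z$.
\item For $T\subset M$ compact and $N\subset M$ closed, the \emph{disjunction energy} is
\[ e_M(T,N)=\inf\{\|\phi\|\mid \phi\in Ham(M,\omega),\ \phi(T)\cap N=\varnothing\}.\]
\end{itemize}

\section{Disjunction energy}\label{energy}

The \emph{rigid locus} of a proper closed subset $N\subset M$ is
\[ R_N=\{x\in N\mid \phi(x)\in N\mbox{ for all }\phi\in Ham(M,\omega)\mbox{ with }\delta(N,\phi(N))=0\}.\]
We use the following results of Usher.

\begin{lemma}\label{quoted}
\begin{itemize}
\item[(i)] $N$ is CH-rigid if and only if $R_N=N$. If $R_N=\varnothing$ then $N$ is weightless. If $\delta(N,N')=0$ then $R_N\subset N\cap N'$. \textup{(\cite[Lemma 4.2]{U14})}
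\item[(ii)] If $F\in C^\infty_c(M)$ vanishes on $R_N$, then its flow preserves $R_N$. \textup{(\cite[Proposition 2.2]{U15} with \cite[Lemma 4.2(iv)]{U14})}
\item[(iii)] If $e_M(T,N)=0$ then $R_N$ is disjoint from the interior of $T$. If $N_1\subset N$ is closed then $R_{N_1}\subset R_N$. \textup{(\cite[Proposition 3.1, Corollary 3.3]{U22})}
\end{itemize}
\end{lemma}

By (ii), the rigid locus of a coisotropic submanifold is a union of characteristic leaves. The next lemma is a variant of the truncation argument in \cite[Lemma 4.3]{U14}.

\begin{lemma}\label{move}
Let $F$ be a smooth function on an open subset of $M$ whose flow is defined on the compact set $T$ for $0\leq t\leq 1$, and put $\hat T=\bigcup_{0\leq t\leq 1}\phi_F^t(T)$. If $|F|\leq c$ on $\hat T\cap N$, then
\[ e_M(T,N)\leq 2c+e_M(\phi_F^1(T),N).\]
\end{lemma}

\begin{proof}
Given $c'>c$, choose a smooth $u\co\R\to\R$ that vanishes near $[-c,c]$ and has $|u(s)-s|\leq c'$ for all $s$. Then $u\circ F$ vanishes near $\hat T\cap N$. So there is a cutoff function $\chi$, with values in $[0,1]$ and equal to $1$ near $\hat T$, such that $F'=\chi\cdot(u\circ F)$ vanishes near $N$. Thus $\phi^1_{F'}$ preserves $N$, and $e_M(T,N)=e_M(\phi^1_{F'}(T),N)$. Since $|F'-\chi F|\leq c'$, the Hofer distance from $\phi^1_{F'}$ to $\phi^1_{\chi F}$ is at most $2c'$. Finally $\phi^1_{\chi F}(T)=\phi^1_F(T)$.
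\end{proof}

We now fix some notation for the basic estimate. Let $C=S^1\times[-1,7]$, with points $q=(\theta,\rho)$ and covectors $p=(p_\theta,p_\rho)$, and put $|p|=\max\{|p_\theta|,|p_\rho|\}$. Here $S^1$ has length one. Choose disjoint closed arcs $I_1,I_2\subset S^1$ and closed arcs $I_i'$ in their interiors, and set
\[ C_0=S^1\times[-1,1],\qquad V_i=I_i'\times[3,4],\qquad W_i=I_i\times[2,7].\]
Fix functions $\chi_i\co C\to[0,1]$ that equal $1$ near $V_i$ and are supported in $I_i\times(2,5)$, and a constant $c_0\geq 1$ with $|d\chi_i|\leq c_0$. For $R,r>0$ let
\[ \mathcal{O}(R,r)=\{(q,p)\in T^*(\operatorname{int}C)\mid |p|<r,\mbox{ or }\rho<1\mbox{ and }|p|<R\}.\]

\begin{prop}\label{estimate}
Let $N\subset M$ be closed, let $Z$ be a symplectic manifold, and identify $Z\times\mathcal{O}(R,r)$ symplectically with an open subset of $M$. Suppose given:
\begin{itemize}
\item compact sets $U,U'\subset Z$ with $U\subset\operatorname{int}U'$;
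\item a smooth $G\co Z\times S^1\to[0,\infty)$ with $\bar G(z):=\int G(z,\theta)\,d\theta>0$ for all $z\in U$;
\item functions $\Lambda_1,\Lambda_2\in C^\infty_c(Z)$ with $|\Lambda_i|\leq a$, where $0<2c_0a\leq\min\{r/3,R/5\}$.
\end{itemize}
Assume that each point $(z,q,p)$ of $N\cap(Z\times\mathcal{O}(R,r))$ satisfies the following conditions.
\begin{itemize}
\item[(i)] If $q\in C_0$ then $p=0$.
\item[(ii)] If $\rho\geq 5$ then $p_\theta=G(z,\theta)$.
\item[(iii)] Either $p_\rho=0$, or else for some $i$ we have $q\in V_i$ and $z\notin\phi^1_{\Lambda_i}(U')$.
\end{itemize}
Then the set $T=U\times\{|\rho|\leq 1/2,\ |p|\leq R/5\}$ satisfies $e_M(T,N)\leq 52c_0a$.
\end{prop}

\begin{proof}
Put $s=2c_0a$. Choose $h\co Z\times S^1\to\R$ with $\partial_\theta h=\bar G-G$, and consider its flow on $Z\times T^*S^1$. At the zeros of $G$ in $U\times S^1$ we have $\dot p_\theta=-\bar G<0$. Away from a neighborhood of these zeros, $G$ has a positive lower bound on $U\times S^1$. Hence for small $\eta>0$ the map $\phi^1_{\eta h}$ sends $U\times S^1\times\{0\}$ into $\{p_\theta<G\}$.

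Take $\eta$ so small that, in addition, $|\eta h|\leq a$ on $U'\times S^1$, and trajectories of $\eta h$ that start over $U$ stay over $U'$ and change $p_\theta$ by at most $s/2$ up to time one. Then choose $0<\kappa\leq s/2$ with
\begin{equation}\label{below}
\phi^1_{\eta h}(U\times S^1\times[-\kappa,\kappa])\subset\{p_\theta<G\}.
\end{equation}
We move $T$ by the time-one maps of four Hamiltonians $F_1,\ldots,F_4$ in turn, and write $T_j$ for the result of the $j$th step.

\emph{Step 1.} Let $F_1=-\rho\,\gamma(p_\theta)$, where $0\leq\gamma\leq 3R/5$, $\gamma(0)=0$, and $\gamma(p_\theta)=3R/5$ for $|p_\theta|\geq\kappa$. The flow preserves $z$, $\rho$ and $p_\theta$, and it adds $\gamma(p_\theta)$ to $p_\rho$. So $T$ stays in $\{|\rho|\leq 1/2,\ |p|\leq 4R/5\}$, where $F_1$ vanishes on $N$ by (i). Points of $T_1$ with $|p_\theta|\geq\kappa$ have $p_\rho\geq 2R/5\geq 2s$.

\emph{Step 2.} Let $F_2=\eta h$. Then $T_2\subset U'\times\{|\rho|\leq 1/2,\ |p|\leq 4R/5\}$. By Step 1 and (\ref{below}), each point of $T_2$ with $|p_\rho|<2s$ has $|p_\theta|\leq s$ and $p_\theta<G(z,\theta)$.

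\emph{Step 3.} Let $F_3=f(p_\rho)$, where $f(0)=0$, $0\leq f'\leq 6$, $f'=6$ on $[-s,s]$, and $f'=0$ outside $(-2s,2s)$. Thus $|F_3|\leq 12s$. The flow adds $f'(p_\rho)$ to $\rho$ and changes no other coordinate. Each point of $T_3$ has $z\in U'$ and is of one of three types:
\begin{itemize}
\item[(a)] $|p_\rho|\geq 2s$ and $|\rho|\leq 1/2$;
\item[(b)] $s\leq|p_\rho|<2s$, $|p_\theta|\leq s$ and $-1/2\leq\rho\leq 13/2$;
\item[(c)] $|p_\rho|<s$, $|p_\theta|\leq s$, $p_\theta<G(z,\theta)$ and $11/2\leq\rho\leq 13/2$.
\end{itemize}

\emph{Step 4.} Let $F_4=\chi_1(q)\Lambda_1(z)+\chi_2(q)\Lambda_2(z)$, so $|F_4|\leq a$. Points of types (a) and (c) are fixed, and they are not in $N$, by (i) and (ii) respectively. For a point of type (b), $q$ is fixed and $p$ changes by at most $c_0a=s/2$. So the point keeps $|p|\leq 5s/2<r$ and $p_\rho\neq 0$. If $q\in V_i$, its $Z$-coordinate ends up in $\phi^1_{\Lambda_i}(U')$. By (iii) the resulting point is not in $N$.

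Thus $T_4\cap N=\varnothing$, and all four motions take place in $Z\times\mathcal{O}(R,r)$. Four applications of Lemma \ref{move} give $e_M(T,N)\leq 0+2a+24s+2a\leq 52c_0a$.
\end{proof}

\section{Two operations on coisotropic submanifolds}\label{operations}

In this section $X$ is a symplectic $4$-manifold, $L\subset X$ is a Lagrangian surface which is closed as a subset, and $Z$ is a connected symplectic manifold. We describe two compactly supported modifications of the coisotropic submanifold $Z\times L\subset Z_\ep\times X$. They apply equally to any submanifold that has this product form near the region being modified.

\subsection{Shearing}
This is the usual suspension of a Hamiltonian flow. Let $S\subset L$ be a compact annulus. Let $F$ be a function defined near $S$ in $X$ which equals $0$ near one boundary circle and $1$ near the other, and let $K\in C^\infty_c(Z)$. For small $\ep$, the time-one map of $-\ep K(z)F(w)$ on $Z_\ep\times X$ is defined near $Z\times S$ and is given by
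\begin{equation}\label{shear}
(z,w)\mapsto\left(\phi_K^{-F(w)}(z),\ \phi_F^{-\ep K(z)}(w)\right).
\end{equation}
Since $K$ is preserved by its own flow, the image of $Z\times S$ is $\bigcup_z\{z\}\times\phi_F^{-\ep K(z)}(S)$. For small $\ep$ each slice is $C^1$-close to $S$ and coincides with $S$ near $\partial S$. Replacing $Z\times S$ by its image therefore gives an embedded coisotropic submanifold. We call this \emph{shearing by $K$ along $S$}.

A leaf that enters the sheared annulus on the side $F=0$ over $z$ leaves it on the side $F=1$ over $\phi_K^{-1}(z)$. Wherever $F$ is pulled back from $L$ in a Weinstein neighborhood, the new slice over $z$ is the graph of $\ep K(z)\,dF$.

\subsection{Bridges}
Let $\Omega=[-2,2]^2$, with coordinates $(\xi,\upsilon)$.

\begin{dfn}
A \emph{bridge} for $L$ is an embedding $\beta\co\Omega\times S^1\to X$ such that $\beta^*\omega_X$ is the pullback of an area form on $\Omega$ and $\beta^{-1}(L)=\{\upsilon=\pm1\}\times S^1$. Its lower and upper \emph{feet} are the open annuli $\beta((-1,1)\times\{\mp1\}\times S^1)$. Their four boundary circles are its \emph{ends}; an end is called left or right according as $\xi=-1$ or $\xi=1$.
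\end{dfn}

Fix a smooth $b\co\R\to[0,1]$, supported in $[-1,1]$, whose only critical point in $(-1,1)$ is a nondegenerate maximum $b(0)=1$. For $-1\leq s\leq 1$ put
\[ \Gamma_s=\{(\xi,\upsilon)\in\Omega\mid \upsilon^2=1-(1+s)b(\xi)\},\qquad L_s=(L\setminus\operatorname{im}\beta)\cup\beta(\Gamma_s\times S^1).\]
Then $L_{-1}=L$. For $s<0$ the curve $\Gamma_s$ consists of a lower and an upper arc, and for $s>0$ it consists of a left and a right arc. The curve $\Gamma_0$ consists of two smooth arcs crossing at the origin. In the Lagrangian surface $L_1$ the two left ends are joined by an annulus, the \emph{left tube}, and the two right ends by the \emph{right tube}.

Let $\sigma\co Z\to[-1,1]$ be a smooth function which has $0$ as a regular value and equals $-1$ somewhere, and everywhere outside a compact set. \emph{Switching the bridge by $\sigma$} means replacing $Z\times L$ by
\[ N=\bigcup_{z\in Z}\{z\}\times L_{\sigma(z)}.\]
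Over the bridge, $N$ is the product of $S^1$ with the zero set in $Z\times\Omega$ of the function $\upsilon^2-1+(1+\sigma(z))b(\xi)$. On this zero set the derivative in the $\Omega$-directions vanishes only where $\xi=\upsilon=\sigma(z)=0$, and there $d\sigma\neq 0$. So the zero set is a smooth hypersurface and $N$ is a submanifold.

The symplectic form of $Z_\ep\times X$ has two-dimensional kernel on $N$, spanned over the bridge by the characteristic direction of the hypersurface and the $S^1$-direction. Hence $N$ is coisotropic for every $\ep$. Along a leaf in the bridge, $\sigma(z)$ is constant. The point $(\xi,\upsilon)$ runs through a whole component of $\Gamma_{\sigma(z)}$, except that the crossing point of $\Gamma_0$ and its four branches must be counted as separate components.

Neither operation destroys connectedness. For shearing this is clear. After switching, every new point is joined within its slice to an end. Also $Z\times(\mbox{an end})$ is connected, and the original feet are still present over any $z$ with $\sigma(z)=-1$.

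Our bridges will all come from the map
\begin{equation}\label{model}
\Psi\co \C\times(\R/2\pi\Z)\to\C^2,\qquad \Psi(\zeta,\alpha)=(\zeta\cos\alpha,\zeta\sin\alpha).
\end{equation}
It pulls back the standard symplectic form to the area form of $\C$. It is an embedding over any compact set $A\subset\C$ with $A\cap(-A)=\varnothing$, and $\Psi(\zeta,\alpha)\in\R^2$ exactly when $\zeta$ is real.

\section{The main construction}\label{construction}

Let $\beta_1,\beta_2$ be disjoint bridges for $L\subset X$. From now on $L_s$ denotes the result of the above replacement in both bridges at once.

\begin{dfn}\label{admissible}
The data $(X,L,\beta_1,\beta_2)$ are \emph{admissible of genus $g$} if the complement in $L$ of the four feet has components $\Delta_1,\Delta_2,L^\circ$ (and possibly others) with the following properties.
\begin{itemize}
\item[(a)] $\Delta_i$ is a disc bounded by the lower left end of $\beta_i$.
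\item[(b)] The interior of $L^\circ$ contains disjoint compact one-holed tori $\Theta_1,\ldots,\Theta_g$.
\item[(c)] The two right ends of $\beta_i$ lie on $\partial L^\circ$ and are joined by an arc $\nu_i\subset L^\circ$. These arcs are disjoint from each other and from the $\Theta_j$. Each $\nu_i$ closes up through the right tube of $\beta_i$ to a two-sided simple closed curve $\mu_i\subset L_1$.
\end{itemize}
\end{dfn}

\begin{theorem}\label{core}
Let $(X,L,\beta_1,\beta_2)$ be admissible of genus $g\geq 8$, and let $Z$ be a connected symplectic manifold of dimension $2m\geq 2$. For every sufficiently small $\ep>0$ there is a coisotropic submanifold $N\subset Z_\ep\times X$, obtained from $Z\times L$ by switching and shearing, and a compact set $T$ whose interior meets $N$, such that $e_{Z_\ep\times X}(T,N)=0$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Hamiltonians on $Z$}\label{hams}
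Inside a Darboux ball of $Z$ choose an open set
\[ Y=\{(x,y,z')\in(\R/\Z)\times\R\times\R^{2m-2}\mid |(y,z')|<1\}\]
on which $\omega_Z$ is a positive constant multiple of $dx\wedge dy+\omega_{std}$. Define
\begin{align*}
U&=\{|x|\leq\tfrac1{10},\ |(y,z')|\leq\tfrac1{10}\}, & U'&=\{|x|\leq\tfrac18,\ |(y,z')|\leq\tfrac18\},\\
D_0&=\{|x-\tfrac12|\leq\tfrac15,\ |(y,z')|\leq\tfrac15\}, & D&=\{|x-\tfrac12|\leq\tfrac13,\ |(y,z')|\leq\tfrac13\}.
\end{align*}
Note that $U'\cap D=\varnothing$. Choose a smooth $H\geq 0$ which is positive on $D_0$ and supported in the interior of $D$. Choose $\sigma\co Z\to[-1,1]$, with $0$ as a regular value, equal to $1$ near the support of $H$ and to $-1$ outside $D$.

Let $v_1,v_2\co\R/\Z\to\R$ be smooth functions of mean zero with $v_1=\frac12$ on $[0,\frac12]$ and $v_2=\frac12$ on $[\frac12,1]$. Choose $P,Q_1,Q_2\in C^\infty_c(Y)$ whose Hamiltonian vector fields on $\{|(y,z')|\leq\frac34\}$ are
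\[ X_P=y\,\partial_x,\qquad X_{Q_i}=v_i(x)\,\partial_y.\]
Let $t$ range over the positive powers of $\sqrt2-1$. Write $t=d_1+d_2\sqrt2$ with $d_1,d_2\in\Z$, and put $d_0=\lfloor 1/t\rfloor$. Since $|d_1-d_2\sqrt2|=1/t$, we have
\begin{equation}\label{length}
|d_0|,\ |d_1|,\ |d_2|\leq 1/t.
\end{equation}
For $i=1,2$ define
\begin{equation}\label{ui}
u_i=\phi_P^{-d_0}\circ\phi_{\sqrt2Q_i}^{d_2}\circ\phi_{Q_i}^{d_1}\circ\phi_P^{d_0}=\phi_P^{-d_0}\circ\phi_{Q_i}^{t}\circ\phi_P^{d_0}.
\end{equation}

\begin{lemma}\label{fingers}
The map $u_i^{-1}$ is the time-one map on $Z_\ep$ of $\Lambda_i=-\ep t\,Q_i\circ\phi_P^{d_0}$. For small $t$, the function $H\circ u_1+H\circ u_2$ is positive on $U$.
\end{lemma}

\begin{proof}
The first statement is immediate from (\ref{ui}). For small $t$ and $(x,y,z')\in U$ we have
\[ u_i(x,y,z')=\big(x-d_0t\,v_i(x+d_0y),\ y+t\,v_i(x+d_0y),\ z'\big).\]
For at least one $i$ we have $v_i(x+d_0y)=\frac12$. Since $1-t<d_0t\leq1$, the corresponding image point lies in $D_0$ when $t$ is small.
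\end{proof}

Set
\[ (K_1,\ldots,K_8)=(P,\,Q_1,\,\sqrt2Q_1,\,P,\ P,\,Q_2,\,\sqrt2Q_2,\,P),\]
and let $K_9,\ldots,K_g\in C^\infty_c(Z)$ be arbitrary. None of these functions depends on $t$.

\subsection{The submanifold}\label{subm}
In each $\Theta_j$ choose a nonseparating annulus $S_j$ and a simple closed curve $l_j$ that crosses it once, both in the interior of $\Theta_j$. There is a properly embedded arc in $\Theta_j$ that misses $S_j$ and crosses $l_j$ once.

Each $\nu_i$ joins two different boundary circles of $L^\circ$, and each $\Theta_j$ has connected boundary. So removing all of these leaves $L^\circ$ connected. Choose a small disc in what remains, and draw disjoint embedded arcs from it to the lower right ends of $\beta_1$ and $\beta_2$, avoiding $\nu_1\cup\nu_2$. We require that the $i$th arc pass through $\Theta_{4i-3},\ldots,\Theta_{4i}$ in this order, each time along an arc of the kind just mentioned, and that it meet no other $\Theta_j$. To see that this is possible, collapse each $\Theta_j$ to a point and use that diffeomorphisms of a connected surface act transitively on finite configurations of interior points.

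Let $E\subset L$ be a thin regular neighborhood of the union of the small disc, the two arcs, the two lower feet, and $\Delta_1,\Delta_2$. Then $E$ is a disc. It meets $\Theta_j$ in a single band for $j\leq 8$, and it meets $\nu_i$ in an initial segment. Remove a smaller open disc from the interior of the initial small disc, and identify the rest of $E$ with the cylinder $C$ of Section \ref{energy}, with $\partial E=\{\rho=7\}$. We can do so in such a way that:
\begin{itemize}
\item $C_0$ lies in the initial small disc;
\item $W_i$ is the part of $E$ cut off by a chord across the $i$th arc, placed beyond all the bands;
\item the interior of $V_i$ contains $\Delta_i$ and the closure of the lower foot of $\beta_i$;
\item the part of $\nu_i$ in $C\setminus V_i$ is a segment $\{\theta_i\}\times(4,7]$, with $\theta_i\in\operatorname{int}I_i'$.
\end{itemize}

Fix a metric on $L$ and a Weinstein neighborhood, of some radius $r_0$, over a neighborhood of the compact set $E\cup\bigcup_j\Theta_j$. Take $r_0$ so small that its closure over the complement of $\operatorname{int}(V_1\cup V_2)$ in this compact set misses both sets $\beta_i([-1,1]^2\times S^1)$.

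Let $S_1',S_2'\subset L_1$ be disjoint thin annuli around $\mu_1,\mu_2$ which miss the $\Theta_j$. We take $S_i'$ to meet $C\setminus(V_1\cup V_2)$ in $I_i''\times(4,7]$, for a small arc $I_i''\subset I_i'$. The submanifold $N$ is obtained from $Z\times L$ in three steps.
\begin{itemize}
\item[(1)] Switch both bridges by $\sigma$.
\item[(2)] Shear by $K_j$ along $S_j$ for $1\leq j\leq g$, using functions $F_j$ pulled back from $L$.
\item[(3)] Shear by $H$ along $S_1'$ and $S_2'$. This makes sense because the slice is $L_1$ for all $z$ near the support of $H$. Use functions $F_i'$ which, near $I_i''\times[4,7]$, are nondecreasing functions of $\theta$ alone.
\end{itemize}
Write $dF_i'=b_i(\theta)\,d\theta$ there. Thus $b_i\geq0$ is supported in $I_i''$ and has integral one.

For small $\ep$, the slice of $N$ over $z\in Z$ has the following form in the Weinstein neighborhood.
\begin{itemize}
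\item[(N1)] Over $\Theta_j$ it is the graph of $\ep K_j(z)\,dF_j$, and this form has norm less than $r_0/2$.
\item[(N2)] Over $I_i''\times(4,7]$ it is the graph of $\ep H(z)b_i(\theta)\,d\theta$.
\item[(N3)] Over $V_i$ it is the zero section if $z\notin D$.
\item[(N4)] Over the rest of $C$ it is the zero section.
\end{itemize}

\subsection{A sequence of charts}
We now keep $N$ fixed and construct, for each $t$, a chart to which Proposition \ref{estimate} applies.

For $j\leq 8$ take a Dehn twist about $l_j$, supported in the interior of $\Theta_j$. Let $\iota\co C\to L$ be the inclusion followed by powers of these twists. The exponents are $\pm d_0,\pm d_1,\pm d_2,\pm d_0$, in this order, for each of the two groups of four tori. The map $\iota$ is an embedding and is the inclusion outside the eight bands. The derivative of the $d$th power of a Dehn twist grows at most linearly in $|d|$. So by (\ref{length}) there is a constant $c_1$, independent of $t$ and $\ep$, with
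\begin{equation}\label{distortion}
\|(d\iota_q^*)^{-1}p\|\leq c_1|p|/t\qquad\mbox{for all }(q,p)\in T^*C.
\end{equation}

On the $j$th band write $\iota^*dF_j=-df_j$, with $f_j=0$ at the end of the band nearer to $C_0$. The function $f_j$ is constant near the other end. Its value there is, up to sign, the intersection number of the twisted band with the core of $S_j$. We choose the signs of the exponents so that these values are $d_0,d_1,d_2,-d_0$ for each group of four bands.

Define $\psi_q\in Ham(Z)$ for $q\in C$ as follows. It is locally constant off the bands and is the identity on $C_0$. On the $j$th band it is $\phi_{K_j}^{f_j(q)}$ composed on the right with the value of $\psi$ at the start of that band. By (\ref{ui}) we have $\psi_q=u_i$ for $q\in W_i$. Put
\[ \Phi(z,q,p)=\Big(\psi_q(z),\ \iota(q),\ (d\iota_q^*)^{-1}p+\ep\sum_jK_j(\psi_q(z))\,dF_j\Big)\in Z_\ep\times T^*L,\]
where each $dF_j$ is extended by zero. Locally, $\Phi$ is the product of a symplectomorphism of $Z$ with a cotangent lift, followed by a map of the form (\ref{shear}). So $\Phi$ is symplectic, and it is injective because $\iota$ is.

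Let $r=r_0t/(2c_1)$. Fix $R>0$ so that $\{|p|<R\}$ lies in the Weinstein neighborhood over $C_0$. By (\ref{distortion}) and (N1), $\Phi$ embeds $Z_\ep\times\mathcal{O}(R,r)$ in $Z_\ep\times X$. Over $C_0$ the map $\Phi$ is the identity, so the set
\[ T=U\times\{|\rho|\leq1/2,\ |p|\leq R/5\}\]
does not depend on $t$. Its interior meets $N$.

By (N1) and (N4), in this chart $N$ is the zero section over $C\setminus(W_1\cup W_2)$. Over $W_i$ the chart is $u_i\times\operatorname{id}$. So conditions (i) and (ii) of Proposition \ref{estimate} hold with
\[ G(z,\theta)=\ep H(u_1(z))\,b_1(\theta)+\ep H(u_2(z))\,b_2(\theta),\]
and $p_\rho=0$ on $N$ except over $V_1\cup V_2$. Let $\Lambda_i$ be as in Lemma \ref{fingers}. If $z\in\phi^1_{\Lambda_i}(U')=u_i^{-1}(U')$, then $u_i(z)\notin D$, so (N3) gives condition (iii). The same lemma shows that $\bar G>0$ on $U$ for small $t$.

Finally, we may take $a=c_2\ep t$, where $c_2=\max_i\max_Z|Q_i|$. Both $a$ and $r$ are proportional to $t$. So the requirement $2c_0a\leq\min\{r/3,R/5\}$ holds for all $t$ at once, provided that
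\[ 2c_0c_2\,\ep\leq\min\{r_0/(6c_1),\ R/5\}.\]
Fix $\ep$ satisfying this inequality and small enough for Section \ref{subm}. Proposition \ref{estimate} gives
\[ e_{Z_\ep\times X}(T,N)\leq 52c_0c_2\,\ep t\]
for all small powers $t$ of $\sqrt2-1$. Letting $t\to0$ proves Theorem \ref{core}.\qed

\section{Weightless examples}\label{weightless}

To make the whole rigid locus empty, we need every leaf, up to a controlled exception, to pass through $T$.

\begin{lemma}\label{surface}
For every $g$ there are admissible data of genus $g$ in $\R^4$ with $L$ compact, such that $\Delta_1,\Delta_2,L^\circ$ are the only components of the complement of the feet and the two upper left ends lie on $\partial L^\circ$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a small circle in the open first quadrant of $\C$. With $\Psi$ as in (\ref{model}), $\Psi(\gamma\times S^1)$ is a Lagrangian torus disjoint from $\R^2$, the torus of \cite{Ch96}. Embed $\Omega$ in the right half-plane as a thin strip that meets $\R$ in $\{\upsilon=-1\}$ and $\gamma$ in $\{\upsilon=1\}$, with $\xi$ increasing in the positive direction along $\R$. Then $\Psi$ restricts to a bridge for the union of $\R^2$ and this torus. Its lower left end bounds a round disc in $\R^2$, and its upper foot does not separate the torus.

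Take a Lagrangian torus $L'\subset\R^4$ and two disjoint Darboux balls in which $L'$ appears as $\R^2$. Put a rescaled copy of the above configuration in each ball. This gives tori $L_1',L_2'$, bridges $\beta_1,\beta_2$, and discs $\Delta_1,\Delta_2\subset L'$.

The union $A$ of the bridges and the discs retracts onto a $2$-complex, so $\R^4\setminus A$ is connected. Hamiltonian diffeomorphisms of $\R^4\setminus A$ therefore act transitively on finite configurations of points equipped with Lagrangian planes. By moving a small Lagrangian torus and then perturbing it, we obtain a Lagrangian torus $L''\subset\R^4\setminus A$ which is transverse to $L'\cup L_1'\cup L_2'$, meets both $L_1'$ and $L_2'$, and meets $L'$ in $d\geq\max\{g,1\}$ points. Lagrangian surgery \cite{P91} at all the intersection points produces an embedded Lagrangian surface $L$, for which $\beta_1,\beta_2$ are still bridges. The complement of the feet consists of $\Delta_1$, $\Delta_2$, and one further component $L^\circ$, whose boundary comprises the other six ends.

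Surgery on $L'\cup L''$ alone would give a compact connected Lagrangian surface in $\R^4$ of Euler characteristic $-2d$. An orientable one has Euler characteristic zero, so this surface is the connected sum of $d$ tori and two projective planes. Now $L^\circ$ contains it with finitely many discs removed. Hence $L^\circ$ contains $g$ one-holed tori and two M\"obius bands, all disjoint. Choose disjoint arcs $\nu_1,\nu_2$ avoiding all of these. If $\mu_i$ is one-sided, reroute $\nu_i$ through the $i$th M\"obius band.
\end{proof}

\begin{prop}\label{wt}
Let $Z$ be a compact connected symplectic manifold of positive dimension. There are $\ep>0$, an open ball $X\subset\R^4$, and disjoint compact connected coisotropic submanifolds $N,N'\subset Z_\ep\times X$ of codimension two which lie in the same Hamiltonian orbit and have $\delta(N,N')=0$.
\end{prop}

\begin{proof}
Let $U$ be as in Section \ref{hams}. Any point of $Z$ can be carried into $\operatorname{int}U$ by the flow of an autonomous Hamiltonian. By compactness, we can choose $g$ and $K_9,\ldots,K_g$ so that each $z\in Z$ has $\phi^1_{K_j}(z)\in\operatorname{int}U$ for some $j$. Take the data of Lemma \ref{surface}. Let $X$ be a ball so large that a neighborhood of $L$ and the bridges is displaceable in $X$, and let $N$ be given by the construction of Section \ref{construction}. We claim that $R_N=\varnothing$.

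Let $L^*$ be the interior of $L^\circ$ with the annuli $S_j$ and $S_i'$ removed. It is connected, and $Z\times L^*$ is an open subset of $N$. Since $R_N$ is a union of leaves,
\[ R_N\cap(Z\times L^*)=Z^*\times L^*\]
for some $Z^*\subset Z$. By Theorem \ref{core} and Lemma \ref{quoted}(iii), $Z^*$ is disjoint from $\operatorname{int}U$. Following a leaf across $S_j$ shows that $Z^*$ is invariant under $\phi^1_{K_j}$. By the choice of the $K_j$, we get $Z^*=\varnothing$.

A leaf that enters $Z\times L^\circ$ or a sheared annulus reaches $Z\times L^*$, and so it misses $R_N$. Three of the four ends of each bridge lie on $\partial L^\circ$, and for $s\neq0$ each component of $\Gamma_s$ leads to at least one of these three. So a point of $R_N$ must have $\sigma(z)=0$ and must lie over one of the closed discs
\[ \hat\Delta_i=\Delta_i\cup\beta_i(\Gamma^-\times S^1),\]
where $\Gamma^-$ is the lower left branch of $\Gamma_0$ together with the crossing point. Thus $R_N\subset Z\times(\hat\Delta_1\cup\hat\Delta_2)$.

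Continuing $\Gamma^-$ smoothly through the crossing point extends $\hat\Delta_i$ to a slightly larger open Lagrangian disc $\Delta_i^+$. Any $w\in\hat\Delta_i$ is carried out of $\hat\Delta_i$ by the flow of some compactly supported vector field on $\Delta_i^+$. This vector field extends to the Hamiltonian vector field of a function $F\in C^\infty_c(X)$ that vanishes on $\Delta_1^+\cup\Delta_2^+$. Regarded as a function on $Z\times X$, $F$ vanishes on $R_N$. By Lemma \ref{quoted}(ii) its flow preserves $R_N$, so $R_N$ contains no point over $w$. This proves the claim.

By Lemma \ref{quoted}(iii) we may replace $N$ by one of its components and still have $R_N=\varnothing$. Then $N$ is weightless, and it is displaceable by the choice of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
Suppose that an open subset of $M$ contains disjoint compact sets $N,N'$ which are at Chekanov--Hofer distance zero in that open set. Then they are at distance zero in $M$. So $e(N,M)=0$, and $N$ is weightless by Lemma \ref{quoted}(i). The existence of such a pair is unaffected by rescaling the symplectic form. Multiplying the form on $Z_\ep\times\R^4$ by $1/\ep$ gives a manifold symplectomorphic to $Z\times\R^4$, so (iii) follows from Proposition \ref{wt}.

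For (ii), apply Proposition \ref{wt} with $Z=\C P^{m}$, where $m=n-k\geq1$. Let
\[ \Pi=S^{2m+1}\times(S^1)^{k-3}\subset\C^{m+1}\times\C^{k-3}=\C^{n-2},\]
with the radius of the sphere chosen so that the symplectic reduction of $\Pi$ is $Z_\ep$. The set $\Pi$ is a level of the moment map of an action of the torus $(S^1)^{k-2}$. The preimages $\tilde N,\tilde N'\subset\Pi\times X$ of $N,N'$ are disjoint compact connected coisotropic submanifolds of $\R^{2n}$ of codimension $k$.

Extend the projection $\Pi\to Z$ radially to a torus-invariant map on a bounded invariant neighborhood $\Pi^+$. Given a compactly supported Hamiltonian on $Z_\ep\times X$, pull it back to $\Pi^+\times X$ and multiply it by an invariant cutoff function equal to $1$ near $\Pi$. This does not increase its oscillation. The new flow preserves $\Pi\times X$ and covers the old one. Hence $\delta(\tilde N,\tilde N')=0$ in the bounded open set $\Pi^+\times X\subset\R^{2n}$. After rescaling, this open set embeds in a Darboux chart of $M$.
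\end{proof}

\section{Local destruction of rigidity}\label{local}

For Theorem \ref{main}(i) we must produce admissible data starting from a single flat piece of a coisotropic submanifold. We do so by joining two different leaves by tubes. The embedding $\Xi$ below separates overlapping sheets by the lifting device familiar from symplectic folding \cite{LM,Gu}.

\begin{prop}\label{flat}
Let $m\geq1$. There is a connected coisotropic submanifold $N\subset\R^{2m}\times\C^2$ which agrees with $\R^{2m}\times\R^2$ outside a compact set, together with a bounded open set $O_0$ and a compact set $T\subset O_0$ whose interior meets $N$, such that $e_{O_0}(T,N\cap O_0)=0$.
\end{prop}

\begin{proof}
We may give $\R^{2m}$ the form $\ep\omega_{std}$, for any $\ep>0$.

\emph{Bridges for a plane.} Take an arc in the upper half-plane from $1$ to $-2$. Embed $\Omega$ as a thin neighborhood of it, meeting $\R$ in $\{\upsilon=-1\}$ near $1$ and in $\{\upsilon=1\}$ near $-2$. Then $\Omega\cap(-\Omega)=\varnothing$, so (\ref{model}) defines a bridge for $\R^2\subset\C^2$. Its feet are concentric annuli, of radii close to $1$ and $2$. The parts of the two real segments that are closer to the origin lie on the same side of the arc. So we can arrange that the left ends are the inner boundary circles of the two feet. Take eleven copies $\beta_1,\ldots,\beta_{11}$ of this bridge, translated by real vectors into disjoint balls.

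\emph{Separating the feet.} Choose a neighborhood $X_0$ of $\R^2$ and disjoint neighborhoods $X_1,\ldots,X_{11}$ of the bridges. If they are thin enough, each $X_j\cap X_0$ splits into two parts with disjoint closures, one around each foot. Choose $\lambda_j\co X_j\to[0,1]$ equal to $0$ near the closure of the lower part and to $1$ near the closure of the upper part. Put
\[ \hat X=(\{0,1\}\times X_0)\cup\bigcup_{j=1}^{11}\{(\lambda_j(w),w)\mid w\in X_j\}\subset\R\times\C^2,\]
and let $\lambda\co\hat X\to\R$ and $\pi\co\hat X\to\C^2$ be the projections. Then $\pi$ is a local diffeomorphism, which we use to make $\hat X$ symplectic. Distinct points with the same image under $\pi$ have values of $\lambda$ that differ by $1$.

The Lagrangian $\hat L=\pi^{-1}(\R^2)$ consists of two planes, and $\lambda$ is locally constant near it. Each $\beta_j$ lifts to a bridge for $\hat L$ with its lower foot on the first plane and its upper foot on the second. Fix a relatively compact open set $X\subset\hat X$ that contains the lifted bridges and meets $\hat L$ in two large open discs.

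\emph{The embedding.} Let $B\subset\R^{2m}$ be the open unit ball, with coordinates $z=(x,y,z')$. For small $\ep$, the time-one map of $3\ep y\lambda$, followed by $\operatorname{id}\times\pi$, is a symplectic immersion
\[ \Xi\co B_\ep\times X\to\R^{2m}_\ep\times\C^2,\qquad \Xi(x,y,z',w)=\big(x-3\lambda(w),\ y,\ z',\ \pi(\phi_\lambda^{3\ep y}(w))\big).\]
Suppose that $(z_1,w_1)$ and $(z_2,w_2)$ have the same image. Then $y_1=y_2$, and $3|\lambda(w_1)-\lambda(w_2)|=|x_1-x_2|<2$. The points $\phi_\lambda^{3\ep y_1}(w_1)$ and $\phi_\lambda^{3\ep y_1}(w_2)$ thus have the same image under $\pi$ and values of $\lambda$ that differ by less than $1$, so they coincide. It follows that $\Xi$ is an embedding. Since the flow of $\lambda$ fixes $\hat L$ pointwise,
\[ \Xi^{-1}(\R^{2m}\times\R^2)=B\times(\hat L\cap X).\]
So any compactly supported modification of $B\times(\hat L\cap X)$ in $B_\ep\times X$ defines a modification of $\R^{2m}\times\R^2$.

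\emph{The modification.} Let $Z\subset B$ be the open ball of radius $\frac12$. Switch the nine bridges $\beta_3,\ldots,\beta_{11}$ by a function on $B$ that equals $1$ on $Z$. Over $Z$ the result is a product $Z\times L$. The surface $L\subset X$ consists of nine spheres, formed by the left tubes and the inner discs, and of a surface of genus eight, formed by joining the two sheets with nine right tubes.

We check that $(X,L,\beta_1,\beta_2)$ is admissible of genus eight. The lower left ends bound round discs in the first sheet. The right ends lie on the boundary of a connected surface $L^\circ$ of genus eight, in which we choose the $\Theta_j$ and then the arcs $\nu_i$. All eleven right tubes are translates of one another. So orientations of the two sheets that extend over one tube extend over all of them. The curves $\mu_i$ therefore lie in an orientable surface and are two-sided.

These data do not depend on $\ep$. For small $\ep$ we may thus apply Theorem \ref{core} in $Z_\ep\times X$, and take $O_0=\Xi(Z\times X)$. The resulting $N$ is connected because it is obtained from $\R^{2m}\times\R^2$ by switching and shearing.
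\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Put $m=n-k$. Near a point of $N_0\cap O$ there are Darboux coordinates in which $N_0$ is $\R^{2m}\times\R^k\subset\R^{2m}\times T^*\R^k$. Any ball in $\R^k$ contains an open set diffeomorphic to the product of a $2$-disc and the torus $T^{k-2}$ (a point if $k=2$). Taking the cotangent lift, we find an open subset of $O$ of the form $O_1\times O_2$. Here $O_1$ is a ball around the origin in $\R^{2m}\times\C^2$, $O_2$ is a neighborhood of the zero section in $T^*T^{k-2}$, and
\[ N_0\cap(O_1\times O_2)=\big((\R^{2m}\times\R^2)\cap O_1\big)\times T^{k-2}.\]
Rescale the submanifold of Proposition \ref{flat} so that $O_0$ and the modified region are relatively compact in $O_1$. Substitute it for the first factor above. This gives a coisotropic submanifold $N$, which is connected if $N_0$ is.

Let $T'\subset O_2$ be a small closed disc bundle. Let $\chi\co O_2\to[0,1]$ be a compactly supported function equal to $1$ near $T'$. If a Hamiltonian supported in $O_0$ disjoins $T$ from the first factor, then its product with $\chi$ disjoins $T\times T'$ from $N$ and has no larger oscillation. So $e_M(T\times T',N)=0$. The interior of $T\times T'$ meets $N$, so $R_N\neq N$ by Lemma \ref{quoted}(iii). By Lemma \ref{quoted}(i), $N$ is not CH-rigid.
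\end{proof}

\begin{remark}\label{spheres}
The nine spheres in the proof of Proposition \ref{flat} are left untouched by Theorem \ref{core}. So the submanifold $N$ just constructed contains a compact Lagrangian submanifold, the product of a torus in $Z$, one of these spheres, and $T^{k-2}$. If $M$ is geometrically bounded, this Lagrangian lies in $R_N$ by \cite[Corollary 4.11]{U14}, and $N$ is not weightless.
\end{remark}

\begin{thebibliography}{HLS}

\bibitem[CZ]{CZ} Cant, D., Zhang, J.: \emph{On the spectral capacity of submanifolds}. arXiv:2409.14142.
\bibitem[Ch96]{Ch96} Chekanov, Yu.: \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}. Math. Z. \textbf{223} (1996), 547--559.
\bibitem[Ch98]{Ch98} Chekanov, Yu.: \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}. Duke Math. J. \textbf{95} (1998), 213--226.
\bibitem[Ch00]{Ch00} Chekanov, Yu.: \emph{Invariant Finsler metrics on the space of Lagrangian embeddings}. Math. Z. \textbf{234} (2000), 605--619.
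\bibitem[Gi]{Gi} Ginzburg, V.: \emph{Coisotropic intersections}. Duke Math. J. \textbf{140} (2007), 111--163.
\bibitem[GG]{GG} Ginzburg, V., G\"urel, B.: \emph{Fragility and persistence of leafwise intersections}. Math. Z. \textbf{280} (2015), 989--1004.
\bibitem[Gu]{Gu} Guth, L.: \emph{Symplectic embeddings of polydisks}. Invent. Math. \textbf{172} (2008), 477--489.
\bibitem[HLS]{HLS} Humili\`ere, V., Leclercq, R., Seyfaddini, S.: \emph{Coisotropic rigidity and $C^0$-symplectic geometry}. Duke Math. J. \textbf{164} (2015), 767--799.
\bibitem[Ke]{Ke} Kerman, E.: \emph{Displacement energy of coisotropic submanifolds and Hofer's geometry}. J. Mod. Dyn. \textbf{2} (2008), 471--497.
\bibitem[LM]{LM} Lalonde, F., McDuff, D.: \emph{The geometry of symplectic energy}. Ann. of Math. (2) \textbf{141} (1995), 349--371.
\bibitem[P91]{P91} Polterovich, L.: \emph{The surgery of Lagrange submanifolds}. Geom. Funct. Anal. \textbf{1} (1991), 198--210.
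\bibitem[SZ]{SZ} Swoboda, J., Ziltener, F.: \emph{Coisotropic displacement and small subsets of a symplectic manifold}. Math. Z. \textbf{271} (2012), 415--445.
\bibitem[U11]{U11} Usher, M.: \emph{Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds}. Israel J. Math. \textbf{184} (2011), 1--57.
\bibitem[U14]{U14} Usher, M.: \emph{Submanifolds and the Hofer norm}. J. Eur. Math. Soc. \textbf{16} (2014), 1571--1616. arXiv:1201.2926.
\bibitem[U15]{U15} Usher, M.: \emph{Observations on the Hofer distance between closed subsets}. Math. Res. Lett. \textbf{22} (2015). arXiv:1409.2577.
\bibitem[U22]{U22} Usher, M.: \emph{Local rigidity, symplectic homeomorphisms, and coisotropic submanifolds}. Bull. Lond. Math. Soc. \textbf{54} (2022). arXiv:1912.13043.

\end{thebibliography}
\end{document}
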